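\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title{The Distance Between the Eigenvalues of Tridiagonal Sign Matrices and the Spectrum of the Feinberg-Zee Random Hopping Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

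\begin{abstract}
Let $\sigma_n$ be the set of eigenvalues of all $n\times n$ tridiagonal sign matrices. Hagger proved that the union of these sets is dense in the spectra of the periodic tridiagonal sign operators. We show that $\sigma_n$ itself converges to the whole spectrum of the Feinberg-Zee Random Hopping Matrix. The Hausdorff distance between the two sets is exactly $2\sin\frac{\pi}{2n+2}$ for all large even $n$, and it is $o(1/n)$ for odd $n$. Away from the origin the error is $O(n^{-1-\eps})$ for some $\eps>0$.
\end{abstract}

\section{Introduction}

For $n\in\N$ let $\sigma_n$ be the set of all eigenvalues of the tridiagonal sign matrices
\[\begin{pmatrix} 0 & l_1 & & \\ k_1 & \ddots & \ddots & \\ & \ddots & \ddots & l_{n-1} \\ & & k_{n-1} & 0 \end{pmatrix}\in\C^{n\times n},\qquad k,l\in\{\pm1\}^{n-1},\]
and put $\sigma_\infty:=\bigcup_n\sigma_n$. Sequences $k,l\in\{\pm1\}^\Z$ define operators on $\ell^2(\Z)$ in the same way. Let $\pi_\infty$ be the union of the spectra of the periodic ones and $\Sigma$ the union of the spectra of all of them. Then $\Sigma$ is the almost sure spectrum of the Feinberg-Zee Random Hopping Matrix \cite{FeZee}. By \cite{CCL1,CCL2},
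\[\sigma_n\subset\pi_\infty\subset\Sigma,\]
these sets are invariant under $\lambda\mapsto i\lambda$ and $\lambda\mapsto\bar\lambda$, and $\lambda\in\Sigma$ if and only if $u_{j+1}+k_ju_{j-1}=\lambda u_j$ has a bounded solution $u\ne0$ for some $k\in\{\pm1\}^\Z$.

Chandler-Wilde, Chonchaiya and Lindner \cite{CCL2} conjectured that $\sigma_\infty$ is dense in $\Sigma$, and Hagger \cite{Ha} proved that it is dense in $\pi_\infty$. The closure of $\pi_\infty$ contains the unit disk \cite{ChaDa} and its preimages under infinitely many polynomials \cite{Ha2,ChaHa}. In \cite{CCL2} it is also shown that $\Sigma$ is covered by the $O(1/n)$-pseudospectra of the $n\times n$ sign matrices. Since these matrices are not normal, this gives no bound for the Hausdorff distance
\[d_n:=\max_{\lambda\in\Sigma}\dist(\lambda,\sigma_n).\]
We compute $d_n$ for all large even $n$ and show that it is of smaller order for odd $n$. Hagger's theorem and the conjecture both follow already from $d_n\to0$.

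The proof uses the Riley slice of Kleinian groups \cite{KeSe,KoSe} and Bowditch's Markoff maps \cite{Bo}. Related qualitative work in that subject includes Martin's theorem that the roots of the polynomials attached to arbitrary group words are dense outside the Riley slice \cite{Ma}, and the recent paper \cite{BC} on Bowditch's conjecture. Neither is needed here. Our main steps are a lower bound for the derivatives of the Farey traces at the cusps (Lemma \ref{growth}) and a way to turn a small trace into an eigenvalue of a matrix of prescribed size (Lemma \ref{local}).

\section{Ten Lemmas and a Theorem}

\begin{thm}\label{theorem}
For all sufficiently large even $n$,
\[d_n=2\sin\frac{\pi}{2n+2}.\]
For odd $n$ we have $d_n=o(1/n)$. Moreover, there is an $\eps>0$ such that, for every $c_0>0$, $\dist(\lambda,\sigma_n)=O(n^{-1-\eps})$ uniformly for $\lambda\in\Sigma$ with $|\lambda|\ge c_0$.
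\end{thm}

We first translate the problem into one about $2\times2$ matrices. For $\lambda\neq0$ put
\[A:=\begin{pmatrix}\lambda&-1/\lambda\\ \lambda&0\end{pmatrix},\quad B:=-i\begin{pmatrix}\lambda&-1/\lambda\\ -\lambda&0\end{pmatrix},\quad E:=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad U:=I+E.\]
Write $c(w)$ for the lower left entry of a matrix $w$, and $w\infty:=w_{11}/c(w)$. A \emph{word} of length $n$ is, up to sign, a product of $n$ factors from $\{A,B,U^{-2}A\}$. By the three-term recurrence for determinants, the upper left entries of these words are, up to powers of $i$, the characteristic polynomials of the $n\times n$ sign matrices. If $w$ has length $n+1$, then $c(w)$ is $\lambda$ times such an entry, again up to a power of $i$. So its non-zero roots lie in $\sigma_n$.

Elements of $\Q\cup\{1/0\}$ are called \emph{slopes}, and $q_s$ is the denominator of $s$. Two slopes are \emph{neighbors}, or form an \emph{edge}, if they are adjacent in the Farey tessellation. Each slope $s\in(0,1)$ is the mediant of an edge $(l,r)$, $l<r$, whose ends are its \emph{parents}. Iterating gives its \emph{ancestors}, down to $0/1$ and $1/1$. The \emph{ladder} of $s$ is the triangulated polygon spanned by $1/0$, $s$ and the ancestors of $s$. Its interior edges are its \emph{rungs}.

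Attach $(A,B)$ to the edge $(0/1,1/1)$. If $(P,Q)$ is attached to $(l,r)$, with mediant $s$, attach $(P,QP)$ to $(l,s)$ and $(PQ,Q)$ to $(s,r)$, and put $P_s:=PQ$. Also put $P_{0/1}:=A$ and $P_{1/1}:=B$. All these pairs satisfy $PQ=-U^2QP$. Hence $P_s$ and $U^{-2}P_s$ are words of length $q_s$ for $s\in[0,1)$. Taking traces in this relation shows that $c(P)$, $-c(Q)$, $c(PQ)$ are the traces $x,y,z$ of $P,Q,PQ$. If $x\ne0$, conjugation by $I+\xi E$ with $|\xi|\le|P\infty|+1$ therefore brings $P,Q$ to the form
\begin{equation}\label{normal}
\begin{pmatrix}x&-1/x\\x&0\end{pmatrix},\quad\begin{pmatrix}z/x&-y/x^2\\-y&y-z/x\end{pmatrix},\qquad\text{so that}\quad P\infty-Q\infty=1+\frac z{xy}.
\end{equation}
There is a symmetric form if $y\neq0$.

Let $\phi_s:=\tr P_s$, a polynomial in $\lambda$ of degree $q_s$, and $\phi_{1/0}:=0$. If $x,y$ are the values of $\phi$ at the ends of an edge and $z,z^-$ its values at their two common neighbors, then the trace identities give
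\begin{equation}\label{markoff}
z+z^-=xy,\qquad zz^-=x^2+y^2.
\end{equation}
A function on all slopes satisfying \eqref{markoff} is a \emph{Markoff map} \cite{Bo}, and $\phi$ extends uniquely to one. We often name a slope by its trace. Define $V_m(2\cos\theta):=\sin m\theta/\sin\theta$. Then $c(P_s^m)=\pm\phi_sV_m(\phi_s)$. The set
\[\Kc:=\{x\in\C:|xV_m(x)|<1\text{ for some }m\in\N\}\]
is open and contains $(-2,2)$ and the open unit disk.

Let $\Hp$ be the open right half-plane. For a slope $s\in[0,1]$ let $\Pc_s$ be the set of $\lambda$ for which the traces of $s$ and of all its ancestors lie in $\Hp$. On $\Pc_s$ put $D_s:=|\phi_s'|/\Re\phi_s$. Part (a) of the first lemma appears in \cite[Section 2.4]{Ax}. We give a proof, which also yields the other parts.

\begin{lem}\label{branch}
(a) $\phi_s\colon\Pc_s\to\Hp$ is conformal and onto. We denote its inverse by $\Lambda_s$.

(b) On $\Lambda_s((0,\infty))$ the traces of the ancestors to the left of $s$ have positive imaginary part, and those to the right have negative imaginary part.

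(c) If $l,r$ are the parents of $s$, then $D_s\ge\max(D_l,D_r)$ and $D_s\ge\sqrt2\min(D_l,D_r)$ on $\Pc_s$.
\end{lem}

\begin{proof}
We may assume $0<s<1$. If $z\in\Hp$ and $z^-\in\overline\Hp$ in \eqref{markoff}, then $xy\in\Hp$ and $x/y+y/x=zz^-/(z+z^-)\in\overline\Hp$. So $x/y\in\overline\Hp$, and neither $x^2$ nor $y^2$ lies in $(-\infty,0]$. Backward induction along the ladder now shows that $\Pc_s$ is closed in $\phi_s^{-1}(\Hp)$. Hence $\phi_s\colon\Pc_s\to\Hp$ is proper.

For large $\lambda$ with argument $\pi\nu/2$, $0\le\nu\le1$, the argument of $\phi_{s'}$ is $\frac\pi2q_{s'}(\nu-s')+o(1)$. The numbers $q_{s'}(\nu-s')$ add under taking mediants. So if they lie in $[-1,1]+4\Z$ for $s$ and all its ancestors, they lie in $[-1,1]$. For $\nu=s$ they lie in $(-1,1)$. Thus a large positive number has exactly one preimage in $\Pc_s$, the one with $\nu\approx s$. This proves (a), and (b) near infinity.

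Suppose that, coming from infinity, an ancestor $x$ first becomes real, say a left one. List its neighbors $y_j$ in the ladder in order. The first is $1/0$ or a left ancestor, the last is $s$ or a left ancestor, and the others are right ancestors. Since $y_{j+1}+y_{j-1}=xy_j$, the number $\Im(y_{j+1}\bar y_j)$ does not depend on $j$. It is $\le0$ for the first pair and $\ge0$ for the last. So the last pair is real, and by \eqref{markoff} all traces are real. This contradicts $\phi_{1/1}=-i\phi_{0/1}\ne0$.

The first part of (c) is the Schwarz-Pick lemma. Applied to $xy$ and $x/y$, where $x=\phi_l$ and $y=\phi_r$, that lemma gives $|x'/x\pm y'/y|\le c_\pm D_s$ with $c_\pm:=\cos(\arg x\pm\arg y)\in[0,1]$. Now add the squares and use $\cos^2\arg x+\cos^2\arg y=1+c_+c_-\ge c_+^2+c_-^2$.
\end{proof}

Let $\Rc$ be the set of $\lambda$ such that $\lambda^2$ lies in the Riley slice. It is open, connected, invariant under $\lambda\mapsto i\lambda,\bar\lambda$, and contains $\{|\lambda|>2\}$. For $\lambda\in\Rc$ the group generated by $U$ and $I+\lambda^2E^T$ is discrete. The Farey polynomials $\Phi_s$ are determined by $\Phi_{1/0}=2$, $\Phi_{0/1}(\rho)=2-\rho$, $\Phi_{1/1}(\rho)=2+\rho$ and the rule that the two polynomials opposite an edge $(l,r)$ sum to $8-\Phi_l\Phi_r$ \cite{EMS}. So $\Phi_s(\lambda^2)=2-\phi_s(\lambda)^2$. We use the theorem of Keen and Series (\cite{KeSe}, \cite[Theorem 2.4]{KoSe}): the branch of $\Phi_s^{-1}((-\infty,-2))$ with asymptotic argument $\pi s$ lies in the Riley slice.

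\begin{lem}\label{riley}
We have $\Lambda_s([2,\infty))\subset\overline\Rc$. On $\overline\Rc$ every word $w$ satisfies $|c(w)|\ge1$. Finally, $\Sigma$ lies in the closure of $\C\setminus\overline\Rc$.
\end{lem}

\begin{proof}
The first claim is the theorem just quoted. The matrices $U^{-1}A$ and $UB$ generate a finite group which normalizes the group above. So $\langle A,B,U\rangle$ is discrete for $\lambda\in\Rc$. By Shimizu's lemma \cite{Sh}, $c(w)=0$ or $|c(w)|\ge1$ there. Since $c(w)$ is a non-zero polynomial and $\Rc$ is open, the second claim follows.

Thus $\log|c(w)|$ is harmonic and non-negative on the interior of $\overline\Rc$, which is connected. At $\lambda=3$ it is at least $\log2$ times the length of $w$. By Harnack's inequality, at every interior point all products of transfer matrices grow at a uniform exponential rate. This is equivalent to uniform hyperbolicity (see \cite{BoGo}), which excludes bounded solutions. So $\Sigma$ misses the interior of $\overline\Rc$.
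\end{proof}

Next we describe the neighbors $y_j$, $j\in\Z$, of a trace $x$ in a Markoff map, numbered consecutively. After conjugating and changing signs, a non-real $x$ has the form $x=2\cos\theta$ with $\theta=p-it$, $0<p\le\pi/2$, $t>0$. As in \cite{Bo}, solving \eqref{markoff} gives
\begin{equation}\label{fan}
y_j=-2i\cot\theta\,\sin\psi_j,\qquad\psi_j=\psi_0+j\theta=:r_j+ih_j.
\end{equation}
The points $\psi_j$ lie on a line $h=\frac tp(r^*-r)$. We put
\[\Gamma:=|\cos\theta|^2,\quad S:=|\sin\theta|^2,\quad T:=|\tan\theta|,\quad\gamma:=\arg\cot\theta.\]
Recall that $|\sin(r+ih)|^2=\sin^2r+\sinh^2h$, $\Gamma-S=\cos2p$ and $\Gamma+S=\cosh2t$. Moreover, $|x|\le2$ if and only if $\sinh t\le\sin p$, and $|y_j|\le2$ if and only if $|\sin\psi_j|\le T$. Finally,
\begin{equation}\label{arg}
\arg\sin\psi_j=\pi/2-\gamma+\arg y_j.
\end{equation}
So for a run of consecutive $y_j$ in the fourth quadrant we can, and always will, take $0<r_j<\pi$. In particular such a run has fewer than $1+\pi/p$ terms.

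The following descent is of the kind used by Ng and Tan \cite{NgTan} for $|x|<1/2$.

\begin{lem}\label{descent}
(a) Let $|x|^2\le12/5$ and let $m\pi$ be a multiple of $\pi$ nearest to $r^*$. There is a half-open interval of length $p$, containing $m\pi$, above which the line satisfies $|\sin\psi|^2<S$.

(b) There is a $J\in\N$ with the following property. In any Markoff map, any slope whose trace satisfies $|x|^2\le12/5$ is joined to a slope with trace in $\Kc$ by a path of at most $J$ edges along which the moduli strictly decrease.
\end{lem}

\begin{proof}
(a) By symmetry let $m=0$ and $0\le r^*\le\pi/2$. We have $\sinh^2t\le\sin^2p-0.4$, so $p>0.6847$. Along the line, $|\sin\psi|^2$ is convex for $|r|\le\pi/4$.

If $p\le\pi/4$, take $[-0.1,p-0.1)$. Here $\kappa:=t/p\le0.403$. At the left end,
\[|\sin\psi|^2\le0.01+\sinh^2(1.671\kappa)\le0.01+3.25\kappa^2<0.4+0.93\kappa^2\le S.\]
At the right end, $|\sin\psi|^2-S\le\sinh(1.671\kappa)\sinh(0.302\kappa)-\sin(0.1)\sin(2p-0.1)<0$.

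If $p>\pi/4$, take $[0,p)$. For $r\ge\pi/2-p$ we have $|h|\le t$, so by convexity only $r=0$ has to be checked. There $h\le\mu t$ with $\mu:=\pi/(2p)\in[1,2]$. Put $b:=\sinh^2t$. Then $b\le\sin^2p-0.4\le p-0.685$ and $\mu^2b\le0.901$. As a function of $\mu^2$, $\sinh^2(\mu t)/\mu^2$ is convex, with values $b$ at $\mu=1$ and $b+b^2$ at $\mu=2$. Hence
\[\frac{\sinh^2\mu t-b}{\sin^2p}\le(\mu^2-1)\frac{b(1+\mu^2b/3)}{\sin^2p}\le1.301\Big(\frac{\pi^2}{4p^2}-1\Big)\frac{p-0.685}{p-0.285}<1,\]
the last step being a cubic inequality in $p$.

(b) By (a), $\min_j|y_j/x|<1$. This is uniform for $x$ in the compact set $\{|x|^2\le12/5\}\setminus\Kc$, which has no real points, and for $\psi_0$ modulo $\theta\Z+\pi\Z$. Now iterate.
\end{proof}

Call $\lambda$ \emph{generic} if $0<\arg\lambda<\pi/4$ and no $\phi_s(\lambda)$, $s\in[0,1]$, is real or imaginary. For such $\lambda$, an edge $(l,r)$ is \emph{good} if $\phi_l$ lies in the first quadrant, $\phi_r$ lies in the fourth, and $\Re(\phi_l/\phi_r)\ge0$ (compare the angle conditions in \cite{Gu}). The \emph{walk} of $\lambda$ starts at the good edge $(0/1,1/1)$. From $(l,r)$, with mediant $s$, it moves to whichever of $(l,s)$ and $(s,r)$ is good. If neither is, the walk is \emph{blocked}. Note that $\lambda\in\Pc_s$ for every vertex $s$ of the walk.

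The \emph{pivot} of an edge is the end whose trace has the smaller modulus (the left end in case of a tie). We describe a vertex $x$ in the first quadrant; the other case is conjugate. Number its neighbors so that $y_0,y_1,\dots$ are the other ends of the successive edges of the walk through $x$. Then $y_{-1},y_0$ are the parents of $x$, and $y_{-1}$ lies in the first quadrant, except that $y_{-1}=0$ for the slope $0/1$. If $x$ has denominator $q$, then $y_k$, $k\ge0$, has denominator between $kq$ and $(k+1)q$.

\begin{lem}\label{blocked}
Suppose that the walk is blocked at $(x,y_{j-1})$, with pivot $x$. Then $|r_{-1}|<\pi/2$, $r_j>\pi/2$ and $h_j>0$. If $r^*\le\pi$, then $r_j>\pi-p$. If $r^*>\pi$, then $r_{j-1}<\pi-p$.
\end{lem}

\begin{proof}
The first edge is never blocked, since $\phi_{1/2}=-i\lambda^2$. Let $\alpha:=\arg x$ and $\beta:=-\arg y_{j-1}$. The preceding edge is good, so $\alpha-\pi/2\le\arg y_{j-2}\le\pi/2-\beta$. As $|x|\le|y_{j-1}|$, the number $y_{j-2}y_j=x^2+y_{j-1}^2$ has argument in $[-2\beta,\alpha-\beta]$. So $|\arg y_j+\beta|\le\pi/2$. Since the walk is blocked, $-\pi\le\arg(y_j/x)<-\pi/2$. By \eqref{fan} this gives
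\[\Im\sin\psi_j=\cos r_j\sinh h_j<0.\]
By \eqref{arg}, either $\psi_{-1}=0$ or $\cos r_{-1}\sinh h_{-1}>0$. If $r_{-1}>\pi/2$, then $h_j<h_{-1}<0$ and $\cos r_j<0$, a contradiction. So $|r_{-1}|<\pi/2$ and $h_{-1}\ge0$.

For $0<r_k<\pi/2$, the condition $\Re(y_k/x)\ge0$ means $-\tanh h_k/\tan r_k\le\tanh t/\tan p$. Since $\tanh(tr/p)/\tan r$ decreases in $r$, we obtain:

(i) if $0<r_k\le p$ and $r^*<0$, then $\Re(y_k/x)<0$;

(ii) if $p\le r_k\le\pi/2$ and $r^*\ge0$, then $\Re(y_k/x)\ge0$.

\noindent If $r^*<0$, then $r_{-1}<0$, and (i) contradicts $\Re(y_0/x)\geq0$. So $r^*\ge0$, and (ii) gives $r_j>\pi/2$, whence $h_j>0$. The last two claims follow from the mirror images of (ii) and (i) under $\psi\mapsto\pi-\psi$.
\end{proof}

\begin{lem}\label{walk}
Let $\lambda\notin\overline\Rc$ be generic. Then every pivot of its walk has modulus at most $2$. If the walk is blocked at $(x,y_{j-1})$, with pivot $x$, then
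\begin{equation}\label{small}
|y_k|^2\le\min(|x|^2,12/5)\quad\text{for some }k\ge j.
\end{equation}
\end{lem}

\begin{proof}
Suppose that some edge has two ends of modulus greater than $2$. By \eqref{markoff}, from the first such edge onwards each mediant has larger modulus than its parents. The walk cannot be blocked at such an edge, for Lemma \ref{blocked} would give
\[|\sin\psi_{j-1}|^2-|\sin\psi_j|^2>\sinh^2t-\sin p\sin(2r_j-p)\ge\sinh^2t-\sin^2p>0.\]
So the walk is infinite. Each vertex lies on finitely many of its edges, so $D_s(\lambda)\to\infty$ along it by Lemma \ref{branch}(c). Every edge has an end $s$ with $|\arg\phi_s|\le\pi/4$. For these, Koebe's distortion theorem gives $\lambda-\Lambda_s(|\phi_s(\lambda)|)=O(1/D_s)$. Hence $\lambda\in\overline\Rc$ by Lemma \ref{riley}, a contradiction.

Now let the walk be blocked. If $|x|^2\le12/5$, use Lemma \ref{descent}(a), in which $m\ge1$. The interval does not contain $r_{j-1}<\pi$, because $|y_{j-1}|\ge|x|$. So it contains some $r_k$ with $k\ge j$. If $|x|^2>12/5$, we have to find $k\ge j$ with $|\sin\psi_k|^2\le0.6\,T^2$.

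Let $T^2\ge5/3$, and choose $k\ge j$ with $h_k\ge0\ge h_{k+1}$. If $|\sin\psi_k|$ and $|\sin\psi_{k+1}|$ both exceeded $1$, we would get $\sinh t>|\cos r_k|+|\cos r_{k+1}|\ge\sin p$. This settles the case. From now on let $T^2<5/3$, so that $\sin^2p\le5/6$ and $p<1.151$.

Let $r^*\le\pi$. Then $0<\pi-r_j<p$ and $0<h_j\le(\pi-r_j)t/p$. According to whether $\pi-r_j\le2p/3$ or not,
\[|\sin\psi_j|^2\le\sin^2\tfrac{2p}3+\sinh^2\tfrac{2t}3\qquad\text{or}\qquad|\sin\psi_{j+1}|^2\le\sin^2\tfrac p3+\sinh^2t.\]
We have $\sin^2\frac{2p}3\le0.6\sin^2p$, $\sin^2\frac p3\le0.2\sin^2p$ and $\sinh t\le\sin p$. So both bounds are at most $0.6\,S\le0.6\,T^2$.

Let $r^*>\pi$. One parent of $x$ has modulus at most $2$. Its point $r+ih$ satisfies $\sinh^2h\le T^2-\sin^2r$ and $r<\min(\pi-p,\pi/2+p)$. Choose $r_k$ within $p/2$ of the multiple of $\pi$ nearest to $r^*$. Then $k\ge j$ and
\[\frac{|h_k|}h\le\frac{\dist(r^*,\pi\Z)+p/2}{r^*-r}\le b:=\frac{\pi+p}{3\pi-2r}\le\frac56.\]
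So $|\sin\psi_k|^2\le\sin^2\frac p2+b^2(T^2-\sin^2r)$. If $r\le1$, use $b^2\le0.34$ and $\sin^2\frac p2\le T^2/4$. Otherwise it suffices that $\sin^2\frac p2+0.158\le0.694\sin^2r$. This follows from $\sin^2\frac p2\le0.356\sin^2p$, because $\sin^2r>0.7$ for $1<r\le\pi/2$, while $\sin^2r\ge\max(\sin^2p,\frac12)$ for $r>\pi/2$.
\end{proof}

We turn to derivatives with respect to $\lambda$. Let $u=y_0$ and $v=y_a$ be two neighbors of $x$, in any consecutive numbering. Put $\psi_u:=\psi_0$ and $\psi_v:=\pi-\psi_a$, and let $r_u,r_v$ be their real parts. Differentiating \eqref{fan} and $\psi_u+\psi_v+a\theta=\pi$ gives
\begin{equation}\label{three}
\frac{x'}x=b_u\frac{u'}u+b_v\frac{v'}v,\qquad b_u:=\frac{\sin^2\theta\sin\psi_u\cos\psi_v}{a\sin\theta\cos\theta\cos\psi_u\cos\psi_v+\sin a\theta},
\end{equation}
with $b_v$ defined symmetrically. The estimates below include the fact that the denominator is not zero. The pair $(b_u,b_v)$ is proportional to $(k_v,k_u)$, where
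\[k_u:=2\cos\psi_u/u,\qquad k_u^2=4/x^2+4/u^2-1.\]
Suppose that $|u|,|x|,|v|\le2$ and that $y_1,\dots,y_{a-1}$ lie in the fourth quadrant. Then $\theta=O(1/a)$, and for large $a$ the numbers $\sin\psi_u$, $\sin\psi_v$, $\sin a\theta$ are $O(\theta)$. Hence
\begin{equation}\label{largea}
|b_u|+|b_v|=O(a^{-3})\qquad(a\to\infty).
\end{equation}
If $u=\phi_{1/0}$, the term with $u$ is absent. For small $a$ we need an explicit bound on the set
\[\Xc:=\{x\in\Hp:12/5\le|x|^2\le4,\ |1-x^2/4|^2\le16/15\}.\]

\begin{lem}\label{contraction}
There is an $\eps_0\in(0,1)$ with the following property. Let $a\ge2$ and $u,x,v\in\Xc$, with $x$ in the first and $y_1,\dots,y_{a-1}$ in the fourth quadrant. If $a=2$, assume $|y_1|\ge|x|$. Put $w:=\sqrt5$ if $a=2$ and $\Im u\,\Im v<0$, and $w:=\frac12(a+\sqrt{a^2+4})$ otherwise. Then
\[|b_u|+|b_v|\le\frac2{w^{1+\eps_0}+w^{-1-\eps_0}}<\frac34.\]
\end{lem}

\begin{proof}
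By \eqref{largea} it is enough to prove $|b_u|+|b_v|<2/(w+w^{-1})$ with a margin depending only on $a$. Let $\alpha:=\arg x$. We have $\cos2\alpha=(1+\Gamma^2-S^2)/(2\Gamma)$, and so
\begin{equation}\label{region}
\Re(4/x^2)\ge0.4,\qquad8\cos2\alpha\ge|x|^2-4/9,\qquad|\alpha|<38^\circ.
\end{equation}
The same holds for $u$ and $v$. It follows that $\kappa:=(u-v)/(u+v)$ satisfies $|\kappa|^2\le0.62$. In the first two cases we show that $\mathcal M:=(|b_u|^2+|b_v|^2)^{-1}>\frac12(w+w^{-1})^2$. To compute $\mathcal M$ we use
\[2|\sin\psi_u\cos\psi_v|^2+2|\cos\psi_u\sin\psi_v|^2=|\sin a\theta|^2+|\sin(\psi_u-\psi_v)|^2.\]

\emph{Case 1: $a=2$.} Put $\omega:=y_1^2/x^2$. Then $1+\cos\psi_u\cos\psi_v=(1-\omega)\sin^2\theta$ and $\sin(\psi_u-\psi_v)=-\kappa\omega\sin2\theta$. So $\mathcal M=2|1-\omega|^2/(1+|\kappa\omega|^2)$. By \eqref{markoff}, $|1+\omega|^2=|\omega||uv|^2/|u+v|^2$. For $M\in\{3.6,4\}$, the parallelogram law and $|\omega|\ge1$ give
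\begin{align*}
2|1-\omega|^2-M(1+|\kappa\omega|^2)&\ge|\omega|\Big(8-M-M|\kappa|^2-\frac{2|uv|^2}{|u+v|^2}\Big)\\
&\ge\frac{2|\omega uv|}{|u+v|^2}\big(8-2M+8\cos\arg(u/v)-|uv|\big).
\end{align*}
By \eqref{region} and the concavity of the cosine, $8\cos\arg(u/v)\ge|uv|-4/9$. So the last bracket exceeds $0.3$ for $M=3.6$. If $\Im u\,\Im v\ge0$, it exceeds $8\cos38^\circ-4$ for $M=4$. These are the required bounds.

\emph{Case 2: $a=3$ and $S>0.6$.} Put $\rho:=y_1/y_2+y_2/y_1$. Then $y_1y_2=x^2/(x-\rho)$, which gives $\cos(\psi_u-\psi_v)=2\sin^2\theta/(\rho-x)-\cos\theta$. Substituting this, we get
\[\mathcal M=\frac{|3F_1+F_2|^2}{2(|F_1|^2+|\rho^2-4|)},\qquad F_1:=(x^2-1)(\rho-x),\quad F_2:=2x+\rho.\]
So $\mathcal M>13/2$ means $|2F_1-\frac32F_2|^2+13|\rho^2-4|<\frac{13}4|F_2|^2$. Put
\[\chi:=\frac{x-1}{x+1},\qquad e:=\kappa^2\chi^3,\qquad f:=x^2-3x+\tfrac72.\]
Then $(y_1-y_2)/(y_1+y_2)=\kappa\chi$ and $2F_1/F_2-\frac32=-f+6ex/(1-e)$. It therefore suffices that
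\begin{equation}\label{athree}
\Big(|f|+\frac{6|ex|}{1-|e|}\Big)^2+\frac{52|\kappa\chi|^2}{|x+1|^2(1-|e|)^2}<3.25.
\end{equation}
By \eqref{markoff}, $4x^2(x-1)^2=(u+v)^2(x-2)-(u-v)^2\chi^2(x+2)$. So $|x|^2|x-1|^2\le4|x-2|$ or $|x|^2|x+1|^2\le4|x+2|$. The latter is impossible since $|x+1|>2.41$. Using $2|x-1|^2=|x|^2-2+|x-2|^2$, the former gives $|x|^2\sqrt{|x|^2-2}\le4$, so $|x|\le1.85$. Also $\alpha>16.7^\circ$ because $S>0.6$. Now $|\chi|$ increases with $|x|$ and $\alpha$, and
\[|f|^2=\big((|x|^2+\tfrac72)\cos\alpha-3|x|\big)^2+(\tfrac72-|x|^2)^2\sin^2\alpha,\]
where the first bracket is convex in $|x|$ and at least $-0.1$. Evaluating at the end points proves \eqref{athree}:
\[\begin{array}{c|cccc}
\alpha&[16.7^\circ,25^\circ]&[25^\circ,32^\circ]&[32^\circ,35^\circ]&[35^\circ,38^\circ]\\\hline
|f|\le&1.18&0.93&0.73&0.71\\
|\chi|^2\le&0.138&0.170&0.187&0.206\\
|x+1|^2\ge&6.20&6.02&5.93&5.84\\
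\text{left side of \eqref{athree}}\le&3.16&3.06&2.87&3.23
\end{array}\]

\emph{Case 3: $a\ge4$, or $a=3$ and $S\le0.6$.} Put
\[m_u:=\frac{\tan\psi_u}{\sin\theta\cos\theta}=\frac i{k_u\cos^2\theta}=:\nu^{-1}e^{i\mu},\qquad\nu>0.\]
Then $b_u=m_u\sin^2\theta/(a+m_u+m_v)$. We will show that
\begin{equation}\label{onesided}
a^2(\nu-S)+2a\cos\mu+4(\sin\mu-S)\ge0.01.
\end{equation}
This says that $\Re((a-2i)(a+2m_u))\ge((a^2+4)S+0.01)|m_u|$. Adding the same inequality for $v$ then finishes the proof.

First, $|r_u|<\pi/2$. Otherwise $r_u+2p<\pi$ would give $p<\pi/4$ and $\sin r_u>\sin2p>\sqrt2\sin p\ge T$. Next, \eqref{region} gives
\begin{equation}\label{rek}
\nu^2\cos(2\arg k_u)=\Gamma^2\Re k_u^2\ge\Gamma\cos2\alpha-0.6\,\Gamma^2\ge0.4-S^2/2.
\end{equation}

We claim that $S<0.8$ and $\nu\ge S$ if $a\ge4$. For $S\le1/2$ this follows from \eqref{rek}, so let $S>1/2$. From $\Im(\psi_u+\psi_v)=at$ we get $\sinh2t\le T$, that is, $\Gamma(\Gamma+S)\le1$. Hence $\Gamma<0.781$ and $p>0.642$. Further, $\cos2\gamma=(1-S^2-\Gamma^2)/(2\Gamma S)\le0.65$, so $\gamma>24.7^\circ$. If $r_u$ or $r_v$ is negative, then \eqref{arg} shows that $\gamma<38^\circ$ and that this number is at least $-0.8\tan(38^\circ-\gamma)>-0.19$; here $0.8$ bounds $\tanh\Im\psi$. As $r_u+r_v=\pi-ap$, it follows that $|r_u|<\pi/4$. Hence
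\[\nu^2=\Gamma S|\cot\psi_u|^2\ge\Gamma S(1+T^{-2}\cos2r_u).\]
This proves the claim if $S\le\Gamma$. If $S>\Gamma$, then $p>\pi/4$ and $r_u+r_v<0$. So $\gamma<38^\circ$, $S<0.8$, $T^2<4/3$ and $|r_u|<0.19$, and again $\nu\ge S$.

By \eqref{rek} we now have $\Re k_u^2>0$ throughout Case 3. Since $\Re\cos\psi_u>0$ and $|\arg u|<38^\circ$, it follows that $|\arg k_u|<45^\circ$. Also $\mu=90^\circ-2\alpha-\arg k_u>-9^\circ$, because $\sin2\alpha\le S$.

If $\mu\le90^\circ$, then $2a\cos\mu+4\sin\mu\ge4$. Now \eqref{onesided} follows from the claim if $a\ge4$, and from $\nu^2\ge0.22$ if $a=3$.

Let $\mu=90^\circ+\eta$ with $\eta>0$, so that $2\alpha+\eta<45^\circ$. With $z:=\cos2\alpha\in[2^{-1/2},1]$ we have
\[\Gamma z-0.6\,\Gamma^2\ge(2z^2-1)(1.15-2\Gamma z+\Gamma^2)=(S^2+0.15)\cos4\alpha.\]
Indeed, the difference is concave in $\Gamma$, and at $\Gamma=0.6$ and $\Gamma=1$ it is a cubic in $z$ with minimum above $0.04$. So \eqref{rek} and the Cauchy-Schwarz inequality give
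\[\nu^2\ge\frac{S^2+0.15}{\cos2\eta}\ge(S^2+0.15)(1+15\sin^4\eta)\ge(S+1.5\sin^2\eta)^2.\]
Moreover, $\cos^2\eta\ge\frac12+\sin^22\alpha$ and $S^2=\sin^22\alpha+(z-\Gamma)^2\le\sin^22\alpha+0.16$. Hence $\cos\eta-S>0.18$. The left side of \eqref{onesided} is therefore at least $1.5a^2\sin^2\eta-2a\sin\eta+0.72>0.05$.
\end{proof}

\begin{lem}\label{growth}
Uniformly on compact subsets of $\Hp$ we have $\Lambda_s'=O(q_s^{-1-\eps_0})$.
\end{lem}

\begin{proof}
By Koebe's distortion theorem it is enough to bound $|\phi_s'|$ from below at $\lambda=\Lambda_s(2)$, for $0<s<1$. Lemma \ref{branch}(b) applies there. Every rung has an end of modulus at most $2$, since otherwise the moduli would increase from some rung up to $s$, as in the proof of Lemma \ref{walk}. So the ladder contains a path $1/0=s_0,s_1,\dots,s_K=s$ whose traces have modulus at most $2$ (compare \cite{Bo}). Choose one which minimizes $\sum_k|\phi_{s_k}|^m$. Here $m$ is so large that replacing a vertex by any set of vertices of smaller modulus lowers the sum.

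Fix $0<k<K$, and let $u,x,v$ be the traces of $s_{k-1},s_k,s_{k+1}$. By minimality $u$ and $v$ are not adjacent. Among the neighbors of $x$ in the ladder, $u$ comes before $v$; otherwise the path would visit a neighbor between them twice. So $u=y_0$ and $v=y_a$ with $a=a_k\ge2$, the vertices $y_1,\dots,y_{a-1}$ lie on the other side of $s$ from $x$, and $s_k$ is a parent of $s_{k+1}$. By minimality again, $|y_l|\ge|x|$ for some $0<l<a$.

Write $q_k:=q_{s_k}$. Let $e_k:=1$ if $s_{k-1},s_k$ lie on different sides of $s$, and $e_k:=0$ otherwise. Then $q_{k+1}\le a_kq_k+e_kq_{k-1}$. So $(q_{k+1},e_{k+1}q_k)$ is bounded entrywise by the image of $(q_k,e_kq_{k-1})$ under
\[\diag(1,e_{k+1})\begin{pmatrix}a_k&1\\1&0\end{pmatrix}\diag(1,e_k).\]
The norm of this matrix is at most the number $w=w_k$ of Lemma \ref{contraction}. Hence $q_K\le\sqrt2\,q_k\,w_k\cdots w_{K-1}$.

We claim that $x\in\Xc$ once $k$ exceeds an absolute constant. By Lemma \ref{riley} no slope in $[0,1]$ has its trace in $\Kc$. So the path of Lemma \ref{descent}(b), starting from a vertex with $|\phi|^2\le12/5$, meets all earlier rungs. Each ladder vertex on that path has $p>0.68$ and so lies on at most five rungs. Thus only boundedly many initial rungs have an end with $|\phi|^2\le12/5$. For later vertices it remains to show that $S^2\le16/15$, and we may assume $S>1$. We have
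\[|\sin\psi_{l-1}|^2+|\sin\psi_{l+1}|^2=2\Gamma|\sin\psi_l|^2+2S|\cos\psi_l|^2.\]
So at a local maximum of $|y_l|$ we get $|\sin\psi_l|^2\le S/(\Gamma+S-1)\le T^2$. Hence $y_0,\dots,y_a$ all have modulus at most $2$. Take $0<l<a$ with $|y_l|\ge|x|$, and put $\zeta:=4/x^2$ and $e^L:=y_{l+1}/y_{l-1}$. By \eqref{markoff}, $\zeta(1+\cosh L)=2y_l^2/(x^2+y_l^2)$, which has real part at least $1$. Hence
\[1-\Re\zeta\le\Re(\zeta\cosh L)\le\big((\Re\zeta)^2+|\zeta|^2\sinh^2\Re L\big)^{1/2}.\]
So $S^2=1+(1-2\Re\zeta)/|\zeta|^2\le\cosh^2\Re L\le16/15$, as claimed.

Thus Lemma \ref{contraction} applies for $k\ge k_0$, an absolute constant. For all $k$, Lemma \ref{branch}(c) and \eqref{largea} give $D_{s_{k+1}}\ge c\,a_k^3D_{s_k}$ with an absolute $c>0$. Since $D_{s_1}\ge1/2$, we get $D_{s_k}\ge c'q_k^2$ for $k\le k_0+1$. This proves the lemma if $K\le k_0+1$.

Otherwise put $X_k:=|\phi_{s_k}'/\phi_{s_k}|$ and let $k\ge k_0$. Lemma \ref{branch}(c) and \eqref{region} give $X_k\ge X_{k-1}\cos38^\circ>\frac34X_{k-1}$. So \eqref{three} forces $X_{k+1}\ge\frac43X_k$ and $b_v\ne0$, that is, $k_u\ne0$. The number $|k_u|$ depends only on the edge $(s_{k-1},s_k)$. It is bounded, and for the last edge it is at least $1$. Put $\omega:=w_k^{2+2\eps_0}|k_v/k_u|$. Lemma \ref{contraction} implies $(1+\omega)(|b_u|^2/\omega+|b_v|^2)\le1$. By \eqref{three} and the Cauchy-Schwarz inequality, $(1+\omega)X_k^2\le\omega X_{k-1}^2+X_{k+1}^2$. In other words,
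\[\frac{X_{k+1}^2-X_k^2}{|k_v|}\ge w_k^{2+2\eps_0}\,\frac{X_k^2-X_{k-1}^2}{|k_u|}.\]
Multiplying over $k_0<k<K$ gives $X_K\ge c''(q_K/q_{k_0+1})^{1+\eps_0}X_{k_0+1}$, and the lemma follows.
\end{proof}

The next lemma produces eigenvalues. It starts from the iteration of Shimizu and J{\o}rgensen \cite{Sh,Jo}. In it, $n$ tends to infinity and all data except $\eta$ may depend on $n$.

\begin{lem}\label{local}
Let $\lambda(\tau)$ be holomorphic on the unit disk, with $\Re\lambda\ge1/n$ and $|\lambda|\le3$. Let $s\in[0,1)$ and $M,N\in\N$ satisfy $MNq_s=o(n/\log^3n)$. Put $g:=U^{-1}P_s^M$, let $W$ be an initial segment of the word $Ug$ or $U^{-1}g$, and put $G:=U^{2N}W$. Suppose that on the disk $|c(g)|\le\eta<1$ and $3\le|\tr G|=O(1)$, and that
\[\|g\|,\quad\|W\|,\quad|c(g)|^{-1},\quad|c(W)|^{-1},\quad|\tfrac{d}{d\tau}\tr G|^{-1}\]
are at most $n^{O(1)}$. Then, for large $n$, $\lambda(\tau)\in\sigma_n$ for some $\tau$.
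\end{lem}

\begin{proof}
The matrix $U^{-1}P_s$ has trace $0$, so its square is $-I$. It follows that all four matrices $U^{\pm1}g$, $U^{\pm1}g^{-1}$ are words. Put $g_0:=g$ and $g_{j+1}:=g_jUg_j^{-1}$. By induction, $U^{\pm1}g_j$ and $U^{\pm1}g_j^{-1}$ are words of length $2^jMq_s$. If $(a_j,c_j)$ is the first column of $g_j$, then
\[g_{j+1}=\begin{pmatrix}1-a_jc_j&a_j^2\\-c_j^2&1+a_jc_j\end{pmatrix}.\]
So with $\delta:=c_j=-c(g)^{2^j}$, $j\geq1$, we have
\[H:=U^{-1}g_{j+2}=I-2\delta E+O(n^{O(1)}|\delta|^{3/2}).\]
Let $\mu^{\pm1}$, $|\mu|>2$, be the eigenvalues of $G$ and $\Pi_\pm$ its spectral projections. Put $\Nc:=\Pi_+H\Pi_-$. Then $\Nc^2=0$, and for $l\ge0$,
\[G^lH^{\pm1}G^{-l}=I\pm\mu^{2l}\Nc+O(n^{O(1)}|\delta|).\]
Since $c(\Pi_+E\Pi_-)=-c(W)^2/(\mu-\mu^{-1})^2$, we have $|c(\Nc)|\ge n^{-O(1)}|\delta|$ as soon as $|\delta|$ is below a suitable negative power of $n$. The kernel of $\Nc$ is then spanned by $(\xi_+,1)$, where $\xi_+$ is the attracting fixed point of $G$.

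Put $X:=\mu^{-2}$ and $X_0:=X(0)$. Choose $\gamma_1,\gamma_2,\ldots\in[-\frac12,\frac12]$ recursively so that
\[f(X):=(1-X/X_0)(1-X/\bar X_0)\Big(1+\sum_{l\ge1}\gamma_lX^l\Big)=\sum_{l\ge0}f_lX^l\]
has integer coefficients. These are $O(1)$. The functions $B^k\infty$, $k\geq1$, are bounded by $n^{O(1)}$ uniformly in $k$, because $z\mapsto\lambda+1/z$ preserves $\{\Re z\ge\Re\lambda\}$. So there is a disk $\Delta$ about $0$, of radius $n^{-O(1)}$, on which $\xi_+$, $B^k\infty$, $\log\mu$ and $\log c(g)$ vary by less than $1/n$, and on whose boundary $|f(X)|\ge n^{-O(1)}$.

Take constants $K_1$ and then $K_2$ sufficiently large. Choose $j$ and $L$ so that $|\delta|$ lies between $n^{-3K_2}$ and $n^{-K_2}$, and $|\delta\mu^{2L}|$ is comparable to $n^{K_1}$, on $\Delta$. Then $2^j$ and $L$ are $O(\log n)$, and
\[w:=\prod_{l=0}^LG^lH^{f_{L-l}}G^{-l}=I+\mu^{2L}f(X)\Nc+O(n^{O(1)+2K_1-K_2}).\]
The exponents $O(1)$ so far do not depend on $K_1$ and $K_2$.

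We now approximate $w$ by a word. Take $j':=j+O(1)$ so large that $g_{j'}-U$ is smaller than a prescribed negative power of $n$. The words $Ug_{j'}$ and $U^{-1}g_{j'}^{-1}$ approximate $U^2$ and $U^{-2}$. The words $Ug_{j'}^{-1}$ and $U^{-1}g_{j'}$ approximate $I$. One of them begins with $W$, and the second begins with $H$. Deleting these initial segments gives words which approximate $W^{-1}$ and $H^{-1}$. There are $O(NL^2)$ factors $U^{\pm2},W^{\pm1},H^{\pm1}$ in $w$, and all partial products have polynomially bounded norm. So $w$ and $wU^2$ are approximated, to any fixed negative power of $n$, by two words of the same length $O(MNq_s\log^3n)=o(n)$. Append $B^k$ to make this length $n+1$.

For one $\iota\in\{0,2\}$, the function $\xi:=B^k\infty+\iota$ satisfies $|\xi-\xi_+|\ge1/2$ on $\Delta$. Let $\tilde w$ be the word approximating $wU^\iota$. Then
\[c(\tilde wB^k)/c(B^k)=1+\mu^{2L}f(X)\,c(\Nc)\,(\xi-\xi_+)+o(1)\]
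on $\Delta$. The middle term vanishes at $\tau=0$ and has modulus greater than $2$ on $\partial\Delta$. By Rouch\'e's theorem, $c(\tilde wB^k)$ has a zero in $\Delta$.
\end{proof}

From now on let $Z:=n/\log^4n$.

\begin{lem}\label{away}
For every $c_0>0$ we have $\dist(\lambda,\sigma_n)=O(Z^{-1-\eps_0})$ uniformly for $\lambda\in\Sigma$ with $|\lambda|\ge c_0$.
\end{lem}

\begin{proof}
By Lemma \ref{riley} and symmetry it suffices to consider generic points $\lambda=\lambda_n\notin\overline\Rc$ which stay away from $0$, and to prove the bound along a subsequence of any given sequence. We pass to subsequences freely.

\emph{Step 1: a criterion.} Let $\lambda(\tau)$ have bounded derivative on a fixed disk about $0$, with $\Re\lambda(0)$ bounded away from $0$ and $|\lambda(0)|\le2+o(1)$. Let $g$ and $W$ be as in Lemma \ref{local}, with $Mq_s=O(Z)$ and norms $n^{O(1)}$. Suppose that $\tr W$, $c(g)$ and $c(W)$ converge, the last two to non-constant functions whose values at $0$ satisfy $|c(g)|<1$ and $c(W)\ne0$. Then $\dist(\lambda(0),\sigma_n)=O(n^{-2})$.

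Indeed, for a large fixed $N$ the limit of $\tr G=\tr W+2Nc(W)$ is non-constant and has modulus greater than $3$ at $0$. The functions $c(g)$ and $\frac d{d\tau}\tr G$ have boundedly many zeros near $0$. So Lemma \ref{local} applies on a disk of radius $n^{-3}$ in $\{|\tau|<n^{-2}\}$ which keeps distance $n^{-3}$ from these zeros.

\emph{Step 2: the walk.} Follow the walk of $\lambda$ up to the first edge $(x,y_{j-1})$, with pivot $x$ of denominator $q$, at which $q\ge Zp$ or \eqref{small} holds. It exists by Lemma \ref{walk}. All traces on the way are bounded away from $0$. Also $q=O(Z)$, since $x$ is the previous pivot or one of its first $2+\pi/p_{\rm prev}$ neighbors.

We need a vertex $\hat x=\phi_{\hat s}=2\cos\hat\theta$, of denominator $\hat q$, which stays in a compact subset of $\Hp$. If $|\arg x|\le\pi/4$, take $\hat x:=x$. Otherwise $p$ and $t$ are bounded below, so $j$ is bounded, and we take $\hat x:=y_{j-1}$. Here we use that a bounded vertex has bounded parents, by \eqref{markoff}, since one parent has modulus at most $2$. In both cases $\hat q=O(Z)$ and $\hat s\ne1/1$.

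If $y_0$ and $y_k$ are bounded neighbors of such a vertex, then \eqref{fan} gives $kt=O(T)$. So in the second case $x$ is the $\hat k$-th neighbor of $\hat x$, with $(\hat k+1)\hat\theta=O(1)$ and $q\le(\hat k+1)\hat q$.

Given an index $k$ with $k\hat\theta=O(1)$, we use the parametrization
\[\lambda(\tau):=\Lambda_{\hat s}(\hat x+\tau)\quad\text{if $k$ is bounded},\qquad\lambda(\tau):=\Lambda_{\hat s}\big(2\cos(\hat\theta+\hat\theta\tau/k)\big)\quad\text{if }k\to\infty.\]
Its derivative is locally bounded by Lemma \ref{growth}. If $k\to\infty$ and $V_k(\hat x)$ is bounded, then
\begin{equation}\label{parabolic}
\cos k\theta\to\pm1,\qquad V_k(\phi_{\hat s})-V_k(\hat x)\to\pm\tau,\qquad\text{where }\theta:=\hat\theta+\hat\theta\tau/k.
\end{equation}
The ancestors of $\hat s$, composed with $\Lambda_{\hat s}$, map $\Hp$ to $\Hp$ and have modulus at least $1$ at the point $2$. So they are locally bounded away from $0$, and the parents are also locally bounded. By \eqref{normal} and \eqref{markoff}, $P\infty-Q\infty$ is bounded on every rung, and so $P_{\hat s}\infty=O(\hat q)$. Hence $P_{\hat s}$ has norm $n^{O(1)}$, and so has every pair with bounded traces attached to an edge at $\hat s$.

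\emph{Step 3: nearly elliptic vertices.} Suppose that $2\le M=O(1/|\hat\theta|)$, $M\hat q=O(Z)$, $|\hat x|\le2$ and $|V_M(\hat x)|\le1/4$. Use the index $M$ and take $g:=U^{-1}P_{\hat s}^M$ and $W:=P_{\hat s}^{M-1}$. Then Step 1 applies, by \eqref{parabolic} and the identities
\[P_{\hat s}^M=V_MP_{\hat s}-V_{M-1}I,\qquad V_M^2-\phi_{\hat s}V_MV_{M-1}+V_{M-1}^2=1.\]

If $q\ge Zp$, then $\hat\theta=O(\hat q/Z)$. Put $M:=\lceil Z/\hat q\rceil+2$ and replace $\hat x$ by $2\cos(\pi/M)$. This moves $\hat x$ by $O(\hat q^2/Z^2)$. By Lemma \ref{growth} it moves $\lambda$ by $O(\hat q^{1-\eps_0}Z^{-2})=O(Z^{-1-\eps_0})$, and we are done.

So let $q<Zp$, and let $k$ be as in \eqref{small}. If $kp\to\infty$, then $t\to0$, so $\hat x=x$ and $t=o(p^2)$. By Dirichlet's theorem there are $1\le l\le10$ and $M\in\N$ with $|l\pi/p-M|\le1/10$. Then $|V_M(x)|\le1/4$, and again we are done.

\emph{Step 4: descent.} It remains to treat $kp=O(1)$. Then $y_k$ has denominator $O(Z)$. If $\hat x=x$, use the index $k$. Otherwise $k$ is bounded and we use the index $\hat k$. Around $\hat x$, formula \eqref{fan} can be written as
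\[y_l=y_0\cos l\theta+\beta V_l,\qquad\beta^2=-\phi_{\hat s}^2-y_0^2\sin^2\theta.\]
Together with \eqref{parabolic}, this shows that the traces at the edge $(x,y_k)$ are locally bounded in $\tau$. Identify the Farey tessellations for different $n$ by matching this edge. The Markoff maps then converge.

Apply Lemma \ref{descent}(b) to the limit at $\tau=0$, starting from $y_k$. By \eqref{small} the path avoids $x$, and it avoids $y_{j-1}$ if that slope stays at a bounded position. So, for large $n$, it ends at a slope $s$ strictly between those of $x$ and $y_{j-1}$. This slope is separated from $(x,y_k)$ by boundedly many triangles. Hence $q_s=O(Z)$, and the pair $(P,Q)$ with $P_s=PQ$ has norm $n^{O(1)}$. Fix $M$ such that $g:=U^{-1}P_s^M$ satisfies $|c(g)|<1$ in the limit at $\tau=0$.

The limit of $c(g)$ is not constant. If the index is bounded, this is because $|c(g)|\ge1$ where $\hat x+\tau=2$, by Lemma \ref{riley}. If it is unbounded, then $\hat s$ has limit trace $2\notin\Kc$ and its neighbors have degree one in $\tau$, so by \eqref{markoff} every slope other than $\hat s$ has positive degree. Finally, at most one of the limit traces of $P,Q,PQ$ vanishes at $0$. If those which do not vanish were constant, all three would be, by \eqref{markoff}. So Step 1 applies with some $W\in\{P,Q,PQ\}$.
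\end{proof}

It remains to look at the origin. Put $\rho_n:=2\sin\frac\pi{2n+2}$.

\begin{lem}\label{origin}
Let $\lambda=\lambda_n\to0$. If $n|\lambda|\to\infty$, or if $n$ is odd, then $\dist(\lambda,\sigma_n)=o(1/n)$. If $n$ is even and large, then $\dist(\lambda,\sigma_n)\le\rho_n$.
\end{lem}

\begin{proof}
If $|\lambda|\ge1/Z$, we may assume $|\arg\lambda|\le\pi/4$. We then apply Lemma \ref{local} on the disk of radius $n^{-2}$ about $\lambda$, with $g=U^{-1}A$, $W=A$ and $N=\lceil2/|\lambda|\rceil$. So let $|\lambda|<1/Z$.

Put $F:=E^T$ and consider a product $\Pi=(I\pm\lambda E)(I\pm\lambda F)(I\pm\lambda E)\cdots$ of $n$ factors. Up to sign, $\Pi_{11}$ (for even $n$) or $\Pi_{12}$ (for odd $n$) is the characteristic polynomial of an $n\times n$ sign matrix. For any $a,b\in\{0,\pm1\}$, four consecutive factors can be given the product $\exp(2\lambda(aE+bF))+O(\lambda^2)$. Let
\[Y(\zeta)=\prod_j\exp\big(\ell_j\zeta(a_jE+b_jF)\big),\qquad a_j,b_j\in\{0,\pm1\},\quad\ell_j\ge0,\quad\sum_j\ell_j\le1,\]
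have boundedly many factors. For $n^{2/3}\le m\le n$ we can then choose the signs so that
\begin{equation}\label{scaling}
\Pi(2\zeta/m)=Y(\zeta)+O(n/m^2)\quad\text{for bounded }\zeta.
\end{equation}
Let $\mathcal Z$ be the set of zeros of all the functions $Y_{11}$. It is invariant under multiplication by numbers $\ge1$, and $Y_{11}=\cos\zeta$ shows that $\pi/2\in\mathcal Z$. The upper left entry of $e^{zE}e^{-bzF}e^{-bzE}e^{zF}$ is $(1-bz^2)^2+z^2$. For $b=1/(4\sin^2\vartheta)$ it vanishes at $z=2e^{i\vartheta}\sin\vartheta$. Rescaling by $2+2b$ gives
\begin{equation}\label{rays}
(4\sin\vartheta+1/\sin\vartheta)\,e^{i\vartheta}\in\mathcal Z\qquad(0<\vartheta\le\pi/2).
\end{equation}

Suppose $n|\lambda|\to\infty$. By symmetry let $\vartheta:=\arg\lambda\in[\pi/4,\pi/2]$, and choose $m$ so that $m\lambda/2$ is the point \eqref{rays}. For odd $n$, append the same four factors in reverse order and double $m$; the upper right entry of the new product is $2Y_{11}Y_{12}$, rescaled. These entries form compact families of non-zero polynomials of degree at most $7$. By \eqref{scaling} and Rouch\'e's theorem, $\dist(\lambda,\sigma_n)=O(|\lambda|n^{-1/8})=o(1/n)$.

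We may now assume that $n\lambda/2\to\zeta_0$, and we take $m=n$. Let $n$ be odd. Put $K_l:=e^{l\zeta E/20}e^{\zeta F/20}$ and $Y:=\prod_{l=0}^2K_le^{\delta\beta_l\zeta E}K_l^{-1}$ with real $\beta_l$. As $\delta\to0$,
\[Y_{12}/\delta\to\zeta\sum_{l=0}^2\beta_l(1+l\zeta^2/400)^2.\]
The sum can be any real quadratic polynomial in $\zeta^2$. So the zeros of the functions $Y_{12}$ are dense in $\C$, and Hurwitz's theorem gives $\dist(\lambda,\sigma_n)=o(1/n)$.

Let $n$ be even and $0\le\arg\lambda\le\pi/4$. The matrix with all signs $+1$ has the eigenvalue $\rho_n$, and $|\lambda-\rho_n|\le\rho_n$ if $|\lambda|\le\sqrt2\rho_n$. Otherwise $\Re\zeta_0\ge\pi/2$, and by Hurwitz's theorem it suffices to show that $\dist(\zeta_0,\mathcal Z)<\pi/2$. This is clear if $\Im\zeta_0<\pi/2$, so assume $\Im\zeta_0\ge\pi/2$ and put $\vartheta:=\arg\zeta_0$. If $\sin^2\vartheta\le1/8$, then $\zeta_0\in\mathcal Z$ by \eqref{rays}. If not, the point \eqref{rays} has modulus at most $3\sqrt2$, which settles the case $|\zeta_0|\ge2.68$.

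The remaining points $\zeta_0$ lie within $1.47$ of $3+1.25i$. Take four factors with $\ell_j=1/4$ and $(a_j,b_j)=(-1,1),(1,1),(1,-1),(-1,-1)$. With $z:=\zeta/4$ and $\omega:=z^2$,
\[Y_{11}=1+2\sin^2z\sinh^2z-\tfrac12\sin2z\sinh2z=1-2\omega+2\omega^2+\tfrac{16}{45}\omega^3-\tfrac2{45}\omega^4+R(\omega),\]
where $|R|<0.002$ for $|\omega|\le0.7$. At $\omega=0.464+0.469i$ the polynomial has modulus below $0.005$, and its derivative has modulus above $2.3$. By Rouch\'e's theorem there is a zero within $0.01$ of this point. It gives a point of $\mathcal Z$ within $0.03$ of $3+1.25i$, and $1.5<\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem}]
The last assertion follows from Lemma \ref{away}, with $\eps:=\eps_0/2$. Choose $\lambda_n\in\Sigma$ with $\dist(\lambda_n,\sigma_n)=d_n$. Every subsequence has a further subsequence which either stays away from $0$ or tends to $0$. So Lemmas \ref{away} and \ref{origin} give $d_n=o(1/n)$ for odd $n$, and $d_n\le\rho_n$ for all large even $n$.

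For the converse, let $n$ be even and let $J_n$ be the matrix with all signs $+1$. Every $n\times n$ sign matrix has the same characteristic polynomial as $DJ_n$ for some diagonal matrix $D$ with entries $\pm1$. The smallest singular value of $DJ_n$ is that of $J_n$, namely $\rho_n$. Hence $\dist(0,\sigma_n)\ge\rho_n$. Since $0\in\Sigma$, we get $d_n\ge\rho_n$.
\end{proof}

Since $0\in\pi_\infty$ and $\sigma_n\subset\pi_\infty\subset\Sigma$, the theorem also holds with the closure of $\pi_\infty$ in place of $\Sigma$. Two questions remain. The proof uses compactness and gives no explicit size from which the formula for even $n$ holds. It also does not determine the order of $d_n$ for odd $n$, where the point $\lambda=2$ gives the lower bound $2-2\cos\frac\pi{n+1}$.

\end{document}
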